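\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Hil}{\mathscr{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bx}{\boldsymbol{x}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Dom}{Dom}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}\newtheorem{definition}{Definition}

\title{Positivity of $F$ in Three-Dimensional\\ Conformal Field Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2011, Jafferis, Klebanov, Pufu, and Safdi conjectured that the constant $F$ of a unitary conformal field theory in three dimensions is positive. Here, we prove this for $F$ defined, following Casini, Huerta, Myers, and Yale, as the universal term in the vacuum mutual information across a thin annulus. We assume only the axioms of a conformal net and that the thermal partition function on the sphere is finite. The result follows from a new inequality valid in every space-time dimension $d\geq 3$: the mutual information across a spherical shell with radii $r<R$ is a convex function of $\bigl(\sqrt{rR}/(R-r)\bigr)^{d-2}$. We also obtain a lower bound on $F$ in terms of the area coefficient and the spectrum of scaling dimensions.
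\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

The degrees of freedom of a conformal field theory (CFT) are counted by the central charge $c$ in two dimensions and by the anomaly coefficient $a$ in four. Both are known to be non-negative, for reasons that involve correlation functions of the stress tensor. In three dimensions their role is played by a constant $F$, which appears in the entanglement entropy of a disk and in the free energy on the 3-sphere \cite{CHM}. No expression for $F$ in terms of local correlation functions is known, and so its sign is less accessible. It was conjectured in \cite{JKPS,KPS} (see also \cite[Sec.~5]{KPSS}) that $F$ is positive in every unitary CFT. We call this the {\bf positivity conjecture}. We prove it here for the definition of $F$ through mutual information \cite{CHMY}, which needs no ultraviolet cutoff.

\bigskip

The rest of Section~\ref{sec:intro} states the results and relates them to earlier work. Section~\ref{sec:def} contains the definitions and the published theorems that we rely on. Section~\ref{sec:large} bounds the mutual information by a partition function. Section~\ref{sec:cuts} establishes a mean value inequality for relative entropy, and Section~\ref{sec:proof} combines the two to prove the main theorem.

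\subsection{Mutual Information}

We describe a CFT in $d\geq 3$ space-time dimensions by a {\bf conformal net} (Definition~\ref{def:net}). It provides a vacuum vector $\Omega$, a von Neumann algebra $\A(D)$ for every double cone $D$, and a conformal Hamiltonian $L$ whose eigenvalues are the scaling dimensions. We put $Z(\beta)=\Tr e^{-\beta L}$ and require it to be finite for all $\beta>0$.

Let $D_R$ be the double cone over the ball of radius $R$ around the origin at time $0$. The observables outside that ball form the commutant $\A(D_R)'$. For $r<R$, let $I(r,R)$ be the vacuum mutual information of $\A(D_r)$ and $\A(D_R)'$. By dilation invariance, it depends only on
\begin{equation}\label{ydef}
\rho=\log\frac{R}{r}\,,\quad\text{or equivalently on}\quad
y=\frac{2\sqrt{rR}}{R-r}=\frac{1}{\sinh(\rho/2)}\,.
\end{equation}
We define the function $f$ on $(0,\infty)$ by
\begin{equation}
I(r,R)=f\bigl(y^{d-2}\bigr)\,.
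\end{equation}
That $f$ is finite is part of the following fact, proved in Section~\ref{sec:large}.

\begin{prop}\label{prop:bound}
In every conformal net, $0<I(r,R)\leq\log Z(2\rho)$. Moreover, $f(\eta)=O(\eta^2)$ as $\eta\to0$.
\end{prop}

For $d=3$, the constant $F$ is defined in \cite{CHMY} by the expansion
\begin{equation}\label{expansion}
I(r,R)=k\,\frac{R+r}{R-r}-2F+o(1)\qquad\text{as }r\to R\,.
\end{equation}
The first term is the area law, and we call $k$ the {\bf area coefficient}. Since $I>0$, the sign of $k$ is clear. The sign of $F$ is not, because $F$ is what remains after subtracting a divergent term.

\subsection{Previous Results}

Casini and Huerta \cite{CH} argued that $F$ decreases along renormalization group flows, by applying strong subadditivity to many boosted circles on one light cone. Their argument gives $F\geq0$ for a theory that can be driven to a gapped phase, but not for a theory without such a flow. It also works with divergent entropies. Its two-dimensional version was recently made rigorous by Kudler-Flam \cite{KF}, while in $d=3$ the rigorous version of Rashkov \cite{Ra} remains conditional. The conjectured bounds on ratios such as $k/F$ in \cite{BCLM} presuppose that $F$ is positive. We know of no general argument for its sign, rigorous or not.

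As for $I(r,R)$, strong subadditivity formally gives convexity in $\rho$ \cite{HT,NN}. This is weaker than convexity in $y$ and does not constrain $F$. The work closest to ours is that of Casini, Test\'e, and Torroba \cite{CTT17,CTT21}. They argued that the modular Hamiltonians of regions bounded by cuts of a null surface differ by commuting generators. From this they derived that mutual information in a CFT is superadditive under null deformations of one of the two regions, and they recovered the unitarity bounds from the resulting differential inequality at large distance.

We take from these works the averaging over boosted spheres \cite{CH}, the use of commuting half-sided translations \cite{CTT17}, and the idea of applying both to mutual information \cite{CTT21}. The formulation of the averaging as a sorting procedure, and the passage from a mean value inequality to convexity in the area, appear in \cite{Ra}. Mutual information is treated through a half-sided inclusion on a doubled Hilbert space in \cite{KF,Ra}. The first part of Proposition~\ref{prop:bound} is of a known type \cite{HS,PW,thermal}, and we include a short proof because we need the object constructed in it.

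The new step is to deform \emph{both} spheres at once, along two different light cones. The inner double cone keeps its future tip at the origin, and the outer one keeps its past tip at infinity. The Lorentz group fixes both of these points, so the mutual information becomes a Lorentz invariant function of one vector. The averaging argument then gives an exact inequality for $f$.

\subsection{A Mean Value Inequality}

The analytic input is a statement about abstract von Neumann algebras. Its terms are defined in Section~\ref{sec:def}. Let $V_+$ be the open future light cone in $\RR^d$, and $\sigma$ the uniform probability measure on the sphere $S^{d-2}$.

\begin{prop}\label{prop:mean}
Let $\Omega$ be a cyclic and separating unit vector for $\M$. Let $x\mapsto e^{iP(x)}$ be a strongly continuous unitary representation of $\RR^d$ such that $P(x)$ is a half-sided translation of $\M$ for every $x\in\overline{V_+}$. Let $\psi$ be a square integrable state on $\M$, and let $S(x)$ be its entropy relative to $\Omega$ on $e^{iP(x)}\M e^{-iP(x)}$. Then $S$ is finite and continuous on $V_+$, and for $0<h<t$,
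\begin{equation}\label{mean}
\int S(t,hn)\,d\sigma(n)\;\leq\;\int S(t+hn^1,0)\,d\sigma(n)\,.
\end{equation}
\end{prop}

For smooth $S$, the limit $h\to0$ of \eqref{mean} reads $\Box S\geq0$. Thus, Proposition~\ref{prop:mean} is a rigorous, integrated form of the differential inequality of \cite{CTT21}. It does not assume a stress tensor or a Markov property.

\subsection{Main Result}

\begin{theorem}\label{thm:1}
For every conformal net in $d\geq3$ space-time dimensions, the function $f$ is convex.
\end{theorem}

Let $f'$ denote the right derivative. In combination with Proposition~\ref{prop:bound}, the theorem yields the positivity conjecture.

\begin{cor}\label{cor:F}
Consider any conformal net in $d=3$.
\begin{enumerate}
\item[(a)] The function $F(y)=\frac12\bigl(yf'(y)-f(y)\bigr)$ is strictly positive and non-decreasing. The limits
\[
k=\lim_{y\to\infty}\frac{f(y)}{y}\,,\qquad F=\lim_{y\to\infty}F(y)
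\]
exist in $(0,\infty]$, and $2F=\sup_{y>0}\bigl(ky-f(y)\bigr)$.
\item[(b)] The expansion \eqref{expansion} holds with finite constants if and only if these two limits are finite, and then they are its constants. In particular, the constant $F$ in \eqref{expansion} is strictly positive.
\item[(c)] If $b=\sup_{\rho>0}\sinh^2(\rho/2)\log Z(2\rho)$ is finite, then
\begin{equation}
F\geq\frac{k^2}{8b}\,.
\end{equation}
The constant $b$ is finite whenever $\log Z(\beta)=O(\beta^{-2})$ as $\beta\to0$.
\end{enumerate}
\end{cor}

\paragraph{Remarks.}
\begin{enumerate}
\item {\it Which $F$.} Our statements concern $F$ as defined by \eqref{expansion}. Its identification with the free energy on the 3-sphere rests on path integral arguments \cite{CHM,CHMY}, and we do not prove it. The two notions can differ by topological contributions \cite{Ra}. For example, a decoupled topological theory adds a non-negative constant to the free energy and nothing to $I(r,R)$.

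\item {\it Finiteness.} We do not claim that $k$ and $F$ are finite. An upper area law is an additional property of a theory, and the lower bounds in Corollary~\ref{cor:F} hold with or without it.

\item {\it Other dimensions.} For every $d\geq3$, the ratio $f(\eta)/\eta$ increases to a limit $k\in(0,\infty]$. So the mutual information diverges at least like the area, and $I(r,R)\leq k\,y^{d-2}$ at all distances. If $d=4$ and $I=ky^2-8a\log y+O(1)$, it follows that $a\geq0$. For $d\geq5$, this constrains the first correction to the area law but not the universal term.
\end{enumerate}

\section{Definitions}
\label{sec:def}

\subsection{Geometric Notions}

We write $x=(x^0,\bx)$, $x^2=(x^0)^2-|\bx|^2$, $e_0=(1,0)$, and $V_-=-V_+$. The open double cone with past tip $p$ and future tip $q$ is $D(p,q)$, so $D_R=D(-Re_0,Re_0)$. Let $G$ be the universal cover of $SO_0(2,d)$. It acts on the Einstein cylinder $\RR\times S^{d-1}$, in which Minkowski space is embedded by
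\begin{equation}\label{embed}
x^0=\frac{\sin\tau}{\cos\tau+\cos\theta}\,,\qquad
\bx=\frac{n\sin\theta}{\cos\tau+\cos\theta}\,,\qquad |\tau|+\theta<\pi\,.
\end{equation}
Here $\theta\geq 0$ is the polar angle and $n\in S^{d-2}$. A {\bf diamond} is an image of $D_1$ under $G$. All double cones, and all translates of $V_+$ and $V_-$, are diamonds.

Let $G_0\subset G$ be the subgroup generated by Minkowski time translations, cylinder time translations, and dilations. It is locally isomorphic to $SL(2,\RR)$ and acts on the time axis by M\"obius transformations. Consider two nested diamonds with tips $p'<p<q<q'$ on the time axis, where $p'=-\infty$ is allowed. Such a pair is determined up to $G_0$ by its cross ratio
\begin{equation}\label{cross}
\frac{(q-p)(q'-p')}{(p-p')(q'-q)}\,.
\end{equation}
For the pair $(D_r,D_R)$, the cross ratio equals $y^2$.

\subsection{Conformal Nets}

\begin{definition}\label{def:net}
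A {\bf conformal net} consists of a Hilbert space $\Hil$ with $\dim\Hil>1$, a strongly continuous unitary representation $U$ of $G$, and a von Neumann algebra $\A(D)$ on $\Hil$ for every diamond $D$, such that:
\begin{enumerate}
\item[(i)] $\A(D)\subset\A(\tilde D)$ if $D\subset\tilde D$, and $U(g)\A(D)U(g)^*=\A(gD)$.
\item[(ii)] The generator $L$ of translations in $\tau$ is positive. The $U$-invariant vectors are the multiples of a unit vector $\Omega$, which is cyclic and separating for every $\A(D)$.
\item[(iii)] The modular group of $(\A(D),\Omega)$ is the conformal flow of $D$, that is, the flow conjugate to the boosts of a wedge (Bisognano--Wichmann property).
\item[(iv)] $Z(\beta)=\Tr e^{-\beta L}<\infty$ for all $\beta>0$.
\end{enumerate}
\end{definition}

For a local net, (iii) is automatic, and $\A(D)'$ is the algebra of the causal complement of $D$ in the cylinder \cite{BGL}. We use locality only through (iii), so nets with Fermi fields are included. Condition (iv) holds, for example, for the free massless scalar and Dirac fields.

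We use two standard consequences of (ii). First, the Minkowski translations $T(x)$ satisfy the spectrum condition. Second, the unitarity bounds \cite{Mi} give
\begin{equation}\label{gap}
L\geq\tfrac12(d-2)\quad\text{on }\Omega^\perp.
\end{equation}

\subsection{Relative Entropy}

Let $\Omega$ be a cyclic and separating unit vector for a von Neumann algebra $\M$, with vector state $\omega$ and modular operator $\Delta$. For a normal state $\psi$ and a von Neumann subalgebra $\N\subset\M$, we write $S_\N(\psi)$ for Araki's relative entropy of $\psi|_\N$ with respect to $\omega|_\N$. It increases with $\N$, is lower semicontinuous in $\psi$, and vanishes only if the two restrictions agree \cite{OP}.

\begin{definition}
A normal state $\psi$ on $\M$ is {\bf square integrable} if there is a vector $\xi$, its {\bf density}, such that $\psi(z)=\langle\xi,\Delta^{1/4}z\Omega\rangle$ for all $z\in\M$.
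\end{definition}

The density is unique because $\Delta^{1/4}\M\Omega$ is dense. We use the following results of Jen\v{c}ov\'a \cite{Je} on Kosaki's symmetric $L_p$ norms of normal functionals relative to $\omega$. These norms increase with $p$, they do not increase under restriction to a subalgebra, and the $L_2$ norm is the norm of the density. For a square integrable state, the R\'enyi divergence $\frac{p}{p-1}\log\|\psi\|_p$ is non-decreasing in $p\in(1,2]$ and tends to $S_\M(\psi)$ as $p\downarrow1$. In particular,
\begin{equation}\label{renyi}
S_\N(\psi)\leq S_\M(\psi)\leq\log\|\xi\|^2\,.
\end{equation}

\begin{lemma}\label{lem:cont}
If the densities of square integrable states $\psi_m$ converge in norm to the density of $\psi$, then $S_\N(\psi_m)\to S_\N(\psi)$ for every $\N\subset\M$.
\end{lemma}

\begin{proof}
For $1\leq p\leq2$, we have that $\|(\psi_m-\psi)|_\N\|_p\leq\|\xi_m-\xi\|\to0$. Hence $\limsup_m S_\N(\psi_m)\leq\frac{p}{p-1}\log\|\psi|_\N\|_p$ for $p\in(1,2]$. Now let $p\downarrow1$. The opposite inequality is lower semicontinuity.
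\end{proof}

For diamonds $D\subset\tilde D$, the {\bf vacuum functional} is $a\otimes b\mapsto\langle\Omega,ab\,\Omega\rangle$, where $a\in\A(D)$ and $b\in\A(\tilde D)'$. Suppose that it extends to a normal state on $\A(D)\,\overline\otimes\,\A(\tilde D)'$. Then the {\bf mutual information} is the entropy of that state relative to $\Omega\otimes\Omega$. It is invariant under $G$.

\subsection{Half-Sided Translations}

\begin{definition}
A {\bf half-sided translation} of $\M$ is a positive self-adjoint operator $Q$ with $Q\Omega=0$ and $e^{isQ}\M e^{-isQ}\subset\M$ for all $s\geq0$.
\end{definition}

We need three theorems about this notion.

\bigskip

\noindent{\bf Borchers' theorem} \cite{Bo}. {\it If $Q$ is a half-sided translation of $\M$, then}
\begin{equation}\label{borchers}
\Delta^{it}Q\Delta^{-it}=e^{-2\pi t}Q\,.
\end{equation}

\noindent{\bf Wiesbrock's theorem} \cite{Wi,AZ}. {\it Let $\N\subset\M$, let $\Omega$ be cyclic for $\N$, and suppose that $\Delta^{-it}\N\Delta^{it}\subset\N$ for $t\geq0$. Then $\N=e^{iQ}\M e^{-iQ}$ for a half-sided translation $Q$ of $\M$, and the modular operator $\Delta_\N$ of $(\N,\Omega)$ satisfies}
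\begin{equation}\label{wiesbrock}
\Delta_\N^{it}\Delta^{-it}=\exp\bigl(i(1-e^{-2\pi t})Q\bigr)\,.
\end{equation}

\noindent{\bf Ceyhan--Faulkner theorem} (\cite{CF}, in the formulation of \cite[Secs.~1 and 5]{HL}). {\it Let $Q$ be a half-sided translation of $\M$, and put $\M(a)=e^{iaQ}\M e^{-iaQ}$. Let $\Phi\in\Dom Q$ be a unit vector. Suppose that, for all $a\geq0$, it is cyclic and separating for $\M(a)$, and its entropies relative to $\Omega$ on $\M(a)$ and on $\M(a)'$ are finite. Then the entropy $s(a)$ on $\M(a)$ is convex on $(0,\infty)$, and for almost every $a>0$,}
\begin{equation}\label{ant}
-s'(a)=2\pi\inf\bigl\{\|Q^{1/2}u\Phi\|^2:\ u\in\M(a)'\text{ unitary}\bigr\}\,.
\end{equation}

\section{Mutual Information and the Partition Function}
\label{sec:large}

\begin{lemma}\label{lem:L2}
For $r<R$, the vacuum functional extends to a square integrable state on $\A(D_r)\,\overline\otimes\,\A(D_R)'$, and its density satisfies $\|\xi\|^2=Z(2\rho)$.
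\end{lemma}

\begin{proof}
We may take $R=1$. Let $\Delta_r$ and $\Delta_1$ be the modular operators of $\A(D_r)$ and $\A(D_1)$, and $J$ the modular conjugation of $\A(D_1)$. Let $V$ implement the dilation that maps $D_r$ onto $D_1$. By (iii), both modular groups belong to the positive energy representation $U|_{G_0}$. For such representations, Buchholz, D'Antoni, and Longo \cite{BDL} proved the identity $\Delta_1^{1/4}V^{-1}\Delta_1^{-1/4}\subset e^{-\rho L}$. Since $V\Delta_rV^{-1}=\Delta_1$, it gives
\[
\Delta_1^{1/4}a\Omega=e^{-\rho L}V\Delta_r^{1/4}a\Omega\qquad\text{for }a\in\A(D_r)\,.
\]
For $b\in\A(D_1)'$, we have that $\Delta_1^{-1/4}b^*\Omega=J\Delta_1^{-1/4}b\Omega$. Therefore,
\[
\langle\Omega,ab\,\Omega\rangle
=\bigl\langle\Delta_1^{-1/4}b^*\Omega,\ \Delta_1^{1/4}a\Omega\bigr\rangle
=\bigl\langle J\Delta_1^{-1/4}b\Omega,\ e^{-\rho L}V\Delta_r^{1/4}a\Omega\bigr\rangle\,.
\]
The bilinear form $(\chi,\zeta)\mapsto\langle J\zeta,e^{-\rho L}V\chi\rangle$ is Hilbert--Schmidt. So it equals $\langle\xi,\chi\otimes\zeta\rangle$ for a vector $\xi$ with $\|\xi\|^2=\Tr e^{-2\rho L}$.

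The modular operator of the tensor product is $\Delta=\Delta_r\otimes\Delta_1^{-1}$. Thus, the normal functional $z\mapsto\langle\xi,\Delta^{1/4}z(\Omega\otimes\Omega)\rangle$ extends the vacuum functional. It is positive on the algebraic tensor product because the two algebras commute. By Kaplansky's density theorem, it is a state.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bound}]
The upper bound follows from Lemma~\ref{lem:L2} and \eqref{renyi}. The product state has a density of norm $1$, whereas $Z(2\rho)>1$. So the two states differ, and $I(r,R)>0$. By \eqref{gap}, for $\rho\geq1$,
\begin{equation}\label{decay}
\log Z(2\rho)\leq Z(2\rho)-1\leq Z(2)\,e^{-(d-2)(\rho-1)}\,.
\end{equation}
Since $e^{-\rho}\leq y^2/4$, the right-hand side is $O(\eta^2)$ with $\eta=y^{d-2}$.
\end{proof}

\section{Piecewise Flat Cuts}
\label{sec:cuts}

In this section, we work under the hypotheses of Proposition~\ref{prop:mean} and prove it. If $\M$ is the algebra of a light cone, then its translates correspond to flat cuts of null infinity, and the average on the left of \eqref{mean} is over tilted cuts. We will rearrange finitely many tilted cuts into nested, piecewise flat ones, and then compare these with untilted cuts. The first task is to construct algebras for the piecewise flat cuts.

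\subsection{The Lattice of Cuts}

By Zorn's lemma, there is a maximal set $\C$ of mutually strongly commuting half-sided translations of $\M$ that contains $P(x)$ for all $x\in\overline{V_+}$. By maximality, $\C$ is closed under sums and non-negative multiples; sums of commuting self-adjoint operators are understood as closures. Let $E=\C-\C$. This is a real vector space, which we order by setting $X\preceq Y$ if $Y-X\in\C$. For $X\in E$, put
\[
\M_X=e^{iX}\M e^{-iX}\,.
\]
By \eqref{borchers}, $\Delta^{-it}\M_X\Delta^{it}=\M_{e^{2\pi t}X}$. The modular operator $\Delta_X=e^{iX}\Delta e^{-iX}$ of $\M_X$ satisfies
\begin{equation}\label{DeltaX}
\Delta_X^{it}\Delta^{-it}=\exp\bigl(i(1-e^{-2\pi t})X\bigr)\,.
\end{equation}

\begin{lemma}\label{lem:lattice}
We have that $\M_Y\subset\M_X$ if and only if $X\preceq Y$. Moreover, $E$ is a vector lattice.
\end{lemma}

\begin{proof}
For the first claim, we may conjugate with $e^{-iX}$ and assume that $X=0$. If $Y\in\C$, then $\M_Y\subset\M$ by definition. Conversely, suppose that $\M_Y\subset\M$. Conjugating with the modular group gives $\M_{\lambda Y}\subset\M$ for all $\lambda>0$. Conjugating this with $e^{iY}$ gives $\M_{(1+\lambda)Y}\subset\M_Y$. So Wiesbrock's theorem applies to $\M_Y\subset\M$, and a comparison of \eqref{wiesbrock} with \eqref{DeltaX} shows that $Y$ is a half-sided translation. It commutes with $\C$, so $Y\in\C$.

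For the second claim, it suffices to show that any $X,Y\in\C$ have an infimum in $E$. Let $\N\subset\M$ be generated by $\M_X$ and $\M_Y$. Then $\Omega$ is cyclic for $\N$. For $t\geq0$, the algebra $\Delta^{-it}\N\Delta^{it}$ is generated by $\M_{e^{2\pi t}X}$ and $\M_{e^{2\pi t}Y}$, so it is contained in $\N$. Thus, $\N=e^{iQ}\M e^{-iQ}$ with $Q$ as in Wiesbrock's theorem.

Every $Q'\in\C$ is a half-sided translation of both $\M_X$ and $\M_Y$, and hence of $\N$. By Borchers' theorem for $\M$ and for $\N$, the unitaries $\Delta^{it}$ and $\Delta_\N^{it}$ rescale $Q'$ by the same factor. So $\Delta_\N^{it}\Delta^{-it}$ commutes with $Q'$, and by \eqref{wiesbrock}, so does $Q$. Maximality gives $Q\in\C$. Finally, for $W\in E$, the algebra $\M_W$ contains both $\M_X$ and $\M_Y$ if and only if it contains $\M_Q$. By the first claim, $Q$ is the infimum of $X$ and $Y$.
\end{proof}

Put $H=P(e_0)$. If $H=0$, then all $P(x)$ vanish and there is nothing to prove, so let $H\neq0$. Let $E_H$ be the sublattice of those $X$ with $-cH\preceq X\preceq cH$ for some $c>0$. It contains every $P(x)$. It is Archimedean, because $0\preceq mX\preceq H$ for all $m\in\mathbb N$ implies the same inequalities between commuting operators, and thus $X=0$.

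By Yosida's representation theorem \cite[\S45]{LZ}, an Archimedean vector lattice with an order unit is isomorphic to a sublattice of $C(K)$ for a compact space $K$, with the unit mapped to $1$. From now on, we identify $E_H$ with such a lattice of functions, with $H=1$. Then $\preceq$ is the pointwise order, and
\begin{equation}\label{affine}
P(x)=x^0+\bx\cdot u\qquad\text{with }u:K\to\RR^{d-1},\quad|u|\leq1\,.
\end{equation}
The bound on $u$ holds because $P(x)\succeq0$ for every future lightlike $x$. Let $E_+$ be the set of non-negative elements of $E_H$. For $X\in E_+$, put
\[
S[X]=S_{\M_X}(\psi)\,.
\]
This is a non-increasing function of $X$, bounded by \eqref{renyi}, and $S(x)=S[P(x)]$.

\subsection{Increasing Differences}

The state $\psi$ need not satisfy the hypotheses of the Ceyhan--Faulkner theorem, so we approximate it by states that do.

\begin{lemma}\label{lem:approx}
There are unit vectors $\Phi_m$ whose states on $\M$ are square integrable, with densities converging to the density $\xi$ of $\psi$, and which have the following properties for every $X\in E_+$. The vector $\Phi_m$ lies in $\Dom X$, it is cyclic and separating for $\M_X$, and its entropies relative to $\Omega$ on $\M_X$ and on $\M_X'$ are finite.
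\end{lemma}

\begin{proof}
For a positive $v\in\M'$, the vector $v\Omega$ induces on $\M$ the functional with density $\Delta^{-1/4}v^2\Omega$. The natural cone of $(\M,\Omega)$ is self-dual, and it is the closure both of $\Delta^{1/4}\M_+\Omega$ and of $\Delta^{-1/4}\M'_+\Omega$ \cite[Sec.~2.5.4]{BR}. Since $\psi$ is positive, $\xi$ lies in this cone. So $\xi$ is a limit of vectors $\Delta^{-1/4}v^2\Omega$ with $v\in\M'$ positive and invertible.

We now smooth such a $v$. For a smooth probability density $g$ supported in $[0,\varepsilon]$, put
\[
v_\varepsilon=\iint g(t)\,g(s)\,\Delta^{it}e^{-isH}\,v\,e^{isH}\Delta^{-it}\,ds\,dt\,.
\]
This operator lies in $\M'$, since $e^{-isH}\M'e^{isH}\subset\M'$ for $s\geq0$. It has the same upper and lower bounds as $v$ and converges strongly to $v$ as $\varepsilon\to0$. For self-adjoint $z\in\M'$, we have that $\|\Delta^{-1/4}z\Omega\|\leq\|z\Omega\|$. Hence $\Delta^{-1/4}v_\varepsilon^2\Omega\to\Delta^{-1/4}v^2\Omega$. The $t$-integration puts $v_\varepsilon\Omega$ into $\Dom\log\Delta$. The $s$-integration, together with \eqref{borchers}, puts it into $\Dom H$.

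After a diagonal choice and normalization, we thus obtain unit vectors $\Phi_m=v_m\Omega\in\Dom H\cap\Dom\log\Delta$, with $v_m\in\M'$ positive and invertible, whose densities converge to $\xi$. We drop the index $m$ and fix $X\in E_+$.

The operator $X$ commutes with $H$ and lies between $0$ and a multiple of $H$, so $\Phi\in\Dom X$. Since $v\in\M_X'$ is invertible, $\Phi$ is cyclic and separating for $\M_X$. Its entropy on $\M_X$ is finite by \eqref{renyi}.

Its entropy on $\M_X'$ equals $\langle\Phi,\log\Delta_{\Phi,\Omega}\,\Phi\rangle$, where the relative modular operator $\Delta_{\Phi,\Omega}$ belongs to the closure of the quadratic form $z\Omega\mapsto\|z^*\Phi\|^2$, $z\in\M_X$ (see \cite[Sec.~2]{HL}). From $\|z^*\Phi\|\leq\|v\|\,\|z^*\Omega\|$ we get $\Delta_{\Phi,\Omega}\leq\|v\|^2\Delta_X$. By operator monotonicity of the logarithm, the entropy is at most $\langle\Phi,\log(1+\|v\|^2\Delta_X)\Phi\rangle$. This is finite if $\Phi\in\Dom\log\Delta_X$. By \eqref{DeltaX},
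\[
\Delta_X^{it}\Phi=\exp\bigl(i(1-e^{-2\pi t})X\bigr)\Delta^{it}\Phi\,,
\]
which is differentiable at $t=0$ because $\Phi\in\Dom X\cap\Dom\log\Delta$. So indeed $\Phi\in\Dom\log\Delta_X$.
\end{proof}

\begin{lemma}\label{lem:incr}
For all $X,Y,Q\in E_+$,
\begin{equation}\label{incr}
S[X+Y]+S[X+Q]\leq S[X]+S[X+Y+Q]\,.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cont}, it suffices to prove this with $\psi$ replaced by the state of one of the vectors $\Phi$ of Lemma~\ref{lem:approx}. Put
\[
s_0(a)=S[X+aQ]\,,\qquad s_1(a)=S[X+Y+aQ]\,.
\]
The operator $Q$ is a half-sided translation of both $\M_X$ and $\M_{X+Y}$, and the Ceyhan--Faulkner theorem applies in both cases. Since $\M_{X+aQ}'\subset\M_{X+Y+aQ}'$, the infimum \eqref{ant} for $s_1$ is taken over a larger set than that for $s_0$. Hence $-s_1'\leq-s_0'$ almost everywhere.

Both functions are convex on $(0,\infty)$. They are continuous at $0$ because they are non-increasing and lower semicontinuous. Integrating over $[0,1]$ gives $s_1(0)-s_1(1)\leq s_0(0)-s_0(1)$, which is \eqref{incr}.
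\end{proof}

We record two special cases. Applying \eqref{incr} to the base point $\min(X,Y)$, with the increments that lead from there to $X$ and to $Y$, gives
\begin{equation}\label{super}
S[X]+S[Y]\leq S[\min(X,Y)]+S[\max(X,Y)]\,.
\end{equation}
Next, let $W\in E_H$, and let $c,t$ be constants with $0\leq W\leq c\leq t$. The base point $t-c$ and the increments $c-W$ and $c+W$ give
\begin{equation}\label{spread}
S[t-W]+S[t+W]\leq S[t-c]+S[t+c]\,.
\end{equation}

\subsection{Sorting}

\begin{proof}[Proof of Proposition~\ref{prop:mean}]
Let $x\in V_+$. By \eqref{incr} with $Y=Q$ constant, the bounded function $a\mapsto S[P(x)+a]$ is midpoint convex near $a=0$, and hence continuous there. For $x'$ near $x$, put $\delta=|x^0-x'^0|+|\bx-\bx'|$. By \eqref{affine} and monotonicity,
\[
S[P(x)+\delta]\leq S(x')\leq S[P(x)-\delta]\,.
\]
So $S$ is continuous on $V_+$.

Now let $n_1,n_2,\ldots$ be an equidistributed sequence in $S^{d-2}$, and fix $N$. Consider the $2N$ functions
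\[
t\pm h\,n_j\cdot u\in E_+\,,\qquad j=1,\ldots,N\,.
\]
A fixed finite sequence of operations $(X,Y)\mapsto(\min(X,Y),\max(X,Y))$, such as bubble sort, puts any $2N$ real numbers in order. So it puts these functions in order at every point of $K$ simultaneously. The result consists of the functions $t\pm hW_j$, where $W_j\in E_+$ is the pointwise $j$-th largest of $|n_1\cdot u|,\ldots,|n_N\cdot u|$. By \eqref{super}, none of the operations decreases the sum of the entropies.

Let $c_{j,N}\in[0,1]$ be the maximum, over all unit vectors $e$, of the $j$-th largest of $|n_1\cdot e|,\ldots,|n_N\cdot e|$. Since $|u|\leq1$, we have that $W_j\leq c_{j,N}$. So \eqref{spread} yields
\begin{equation}\label{finiteN}
\frac1{2N}\sum_{j=1}^N\sum_{\pm}S(t,\pm hn_j)
\leq\frac1{2N}\sum_{j=1}^N\sum_{\pm}S[t\pm hW_j]
\leq\frac1{2N}\sum_{j=1}^N\sum_{\pm}S(t\pm hc_{j,N},0)\,.
\end{equation}

As $N\to\infty$, the left-hand side tends to the left-hand side of \eqref{mean}. For any sequence of unit vectors $e_N$, the empirical distribution of $|n_1\cdot e_N|,\ldots,|n_N\cdot e_N|$ converges weakly to the distribution of $|n^1|$ under $\sigma$. This follows from equidistribution, compactness of the sphere, and rotation invariance of $\sigma$. Since $d\geq3$, the limiting distribution function is continuous and strictly increasing on $[0,1]$. Therefore, for $0<\alpha<1$, the numbers $c_{\lceil\alpha N\rceil,N}$ converge to the number $c(\alpha)$ defined by $\sigma\bigl(|n^1|>c(\alpha)\bigr)=\alpha$. By bounded convergence, the right-hand side of \eqref{finiteN} tends to
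\[
\frac12\int_0^1\sum_\pm S\bigl(t\pm hc(\alpha),0\bigr)\,d\alpha=\int S(t+hn^1,0)\,d\sigma(n)\,.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}
\label{sec:proof}

The proof has three steps. We find one representation of $\RR^d$ on $\Hil\otimes\Hil$ that shrinks the inner diamond and enlarges the outer one. We then compute the mutual information along its orbit and insert it into Proposition~\ref{prop:mean}. The result is Jensen's inequality for $f$ with respect to a family of distributions rich enough to force convexity.

\bigskip

Let $w\in G$ be the cylinder time translation $\tau\mapsto\tau-\pi$. By \eqref{embed}, it maps $V_+$ onto $V_-$, where it is given by $w(x)=(-x^0,\bx)/x^2$. It preserves the causal order. With $\bar x=(x^0,-\bx)$, it follows that
\begin{equation}\label{wV}
w(V_++\bar x)=D(-x/x^2,0)\qquad\text{for }x\in V_+\,.
\end{equation}
On $\Hil\otimes\Hil$, we define
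\begin{align*}
e^{iP(x)}&=U(w)T(\bar x)U(w)^*\otimes T(x)\,,\\
\M(x)&=e^{iP(x)}\bigl(\A(V_-)\,\overline\otimes\,\A(V_-)'\bigr)e^{-iP(x)}\,.
\end{align*}
The vector $\Omega\otimes\Omega$ is invariant under $e^{iP(x)}$, and it is cyclic and separating for every $\M(x)$.

\begin{lemma}\label{lem:geom}
For $x\in\overline{V_+}$, the operator $P(x)$ is a half-sided translation of every $\M(x')$. For $x\in V_+$,
\begin{equation}\label{Mx}
\M(x)=\A\bigl(D(-x/x^2,0)\bigr)\,\overline\otimes\,\A(V_-+x)'\,,
\end{equation}
and the pair of diamonds in \eqref{Mx} is the image under $G$ of a pair $(D_r,D_R)$ with $y=1/\sqrt{x^2}$.
\end{lemma}

\begin{proof}
By covariance,
\[
\M(x)=\A\bigl(w(V_++\bar x)\bigr)\,\overline\otimes\,\A(V_-+x)'\,.
\]
Let $x\in\overline{V_+}$. Then $V_++\bar x\subset V_+$ and $V_-+x\supset V_-$, so $\M(x)\subset\M(0)$. The generators on both tensor factors are positive by the spectrum condition. This proves the first claim for $x'=0$, and conjugation with $e^{iP(x')}$ gives it in general. Equation \eqref{Mx} follows from \eqref{wV}.

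A Lorentz transformation $\Lambda$ maps the pair of diamonds for $x$ to the pair for $\Lambda x$. So we may assume that $x=\alpha e_0$ with $\alpha=\sqrt{x^2}$. The four tips then lie on the time axis, at $-\infty<-1/\alpha<0<\alpha$, and their cross ratio \eqref{cross} is $1/\alpha^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $0<h<t$, and choose $\delta$ with $0<\delta<t-h$. By Lemmas~\ref{lem:L2} and~\ref{lem:geom}, the vacuum functional is a square integrable state $\psi$ on $\M=\M(\delta e_0)$. For $x\in\delta e_0+V_+$, its restriction to $\M(x)$ is the vacuum functional of the pair of diamonds in \eqref{Mx}. So, in the notation of Proposition~\ref{prop:mean},
\[
S(x-\delta e_0)=f\bigl((x^2)^{-(d-2)/2}\bigr)\,.
\]
As $\delta$ can be taken arbitrarily small, $f$ is continuous. Inequality \eqref{mean}, with $t-\delta$ in place of $t$, becomes
\begin{equation}\label{jensen}
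f\bigl((t^2-h^2)^{-(d-2)/2}\bigr)\leq\int f\bigl((t+hn^1)^{-(d-2)}\bigr)\,d\sigma(n)\,.
\end{equation}

The argument of $f$ on the left is the mean of the argument on the right:
\begin{equation}\label{poisson}
\int(t+hn^1)^{-(d-2)}\,d\sigma(n)=(t^2-h^2)^{-(d-2)/2}\,.
\end{equation}
Indeed, the integral over $S^{d-2}$ of a function on the light cone that is homogeneous of degree $-(d-2)$ is Lorentz invariant, so we may evaluate \eqref{poisson} in the frame where $h=0$.

Given $\eta_0>0$, choose $h$ small and then $t$ such that \eqref{poisson} equals $\eta_0$. The random variable $\eta=(t+hn^1)^{-(d-2)}$ has mean $\eta_0$, is not constant, and is uniformly as close to $\eta_0$ as we wish. By \eqref{jensen}, $f(\eta_0)\leq\mathbb E f(\eta)$.

Suppose that $f$ is not convex. Then there are a compact interval and an affine function $\ell$, equal to $f$ at the endpoints, such that $f-\ell$ has a positive maximum on the interval. Let $\eta_0$ be the largest point at which the maximum is attained, and take $\eta$ as above with values in the interval. Since $\eta>\eta_0$ with positive probability, $\mathbb E(f-\ell)(\eta)<(f-\ell)(\eta_0)$. But $\mathbb E\,\ell(\eta)=\ell(\eta_0)$, so this contradicts $f(\eta_0)\leq\mathbb E f(\eta)$.
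\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:F}]
For $d=3$, we have that $\eta=y$.

(a) By Theorem~\ref{thm:1} and Proposition~\ref{prop:bound}, $f$ is convex and positive, with $f(0+)=f'(0+)=0$. So $f'$ is non-decreasing, $f'(y)\geq f(y)/y>0$, and $f'(y)$ and $f(y)/y$ tend to the same limit $k\in(0,\infty]$. We can write
\[
2F(y)=\int_0^y\bigl(f'(y)-f'(s)\bigr)\,ds\,.
\]
This is non-decreasing in $y$. It is strictly positive because $f'(s)\to0<f'(y)$ as $s\to0$.

Convexity gives $2F(y)\geq y_0f'(y)-f(y_0)$ for all $y,y_0>0$. Letting $y\to\infty$ yields $2F\geq ky_0-f(y_0)$. On the other hand, $2F(y)\leq ky-f(y)$. Together, these inequalities prove the formula for $2F$.

(b) If $k<\infty$, then $ky-f(y)$ is non-decreasing, so by (a) it converges to $2F$. Since $(R+r)/(R-r)=\sqrt{1+y^2}=y+o(1)$, this is \eqref{expansion} whenever $F<\infty$. Conversely, if \eqref{expansion} holds with finite constants, then $f(y)/y$ tends to its first constant, and $ky-f(y)$ tends to twice its second one.

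(c) By Proposition~\ref{prop:bound} and \eqref{ydef}, $f(y)\leq by^2$. Hence
\[
2F\geq\sup_{y>0}\,(ky-by^2)=\frac{k^2}{4b}\,.
\]
The expression defining $b$ is bounded for $\rho\geq1$ by \eqref{decay}. It is bounded for $\rho\leq1$ if $\log Z(\beta)=O(\beta^{-2})$.
\end{proof}

\end{document}
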